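\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\title[Dispersive estimates modulo finite rank]{Dispersive estimates modulo finite rank for arbitrary time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\maketitle

\section{Introduction}
We consider, in dimension $d\ge3$, the Schr\"odinger equation
\begin{equation}\label{eq}
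i\partial_t\psi=-\Delta\psi+V(x,t)\psi,\qquad \psi(0)=\psi_0\in L^2(\R^d),
\end{equation}
where $V$ is real, measurable, and satisfies
\begin{equation}\label{hyp}
|V(x,t)|\le M\la x\ra^{-\sigma},\qquad \sigma>2.
\end{equation}
The propagator $U(t,s)$ is unitary, so $\|\psi(t)\|_2$ is constant. This is the only conservation law at our disposal.

Put $2^*=2d/(d-2)$. When $V$ is static and zero is neither an eigenvalue nor a resonance of $-\Delta+V$, one has \cite{rodsch,gol}
\begin{align*}
\|P_c\psi\|_{L^2_tL^{2^*}_x}&\les\|\psi_0\|_2&&\text{(endpoint Strichartz)},\\
\|\la x\ra^{-s}P_c\psi\|_{L^2_tL^2_x}&\les\|\psi_0\|_2,\quad s>1&&\text{(local decay)}.
\end{align*}
Here $P_c$ projects on the continuous spectrum, and $1-P_c$ has finite rank. Up to a dispersive error, all solutions therefore lie in one finite-dimensional space.

Once $V$ depends on time, spectral theory no longer provides $P_c$. The potential can capture a wave, hold it for an arbitrarily long time and release it. In low dimensions it can do so at arbitrarily large length scales. To our knowledge, the global estimates known for large potentials all assume some structure in $t$, such as integrability, (quasi-)periodicity, or a derivative that decays.

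We show that the finite-dimensional picture holds with no such assumption, and with no spectral assumption either. It follows from (\ref{hyp}) and the conservation of mass.

\section{Main result}
\begin{theorem}\label{main}
Let $d\ge3$, $\sigma>2$, $M>0$. Take $q=2^*$ if $d\ge5$, and any $q\in(2^*,\infty)$ if $d=3,4$. There are $N$ and $C$, depending only on $d,\sigma,M,q$, with the following property.

For every real $V$ satisfying (\ref{hyp}) there are bounded projections $\Pi(t)$ on $L^2$, of rank at most $N$, such that every solution of (\ref{eq}) obeys
\begin{equation}\label{str}
\|(1-\Pi(t))\psi(t)\|_{L^2_t(\R;\,L^{2^*}_x+L^q_x)}\le C\|\psi_0\|_2.
\end{equation}
The projections follow the flow between integer times: $\Pi(t)=U(t,n)\Pi(n)U(n,t)$ for $n\le t<n+1$.
\end{theorem}

Local decay follows in every dimension $d\ge3$, with the same weights as for the free equation. It has a version with no projection at all: the probability of finding $N+1$ fermions near the origin is integrable in time.

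\begin{corollary}\label{cor}
Let $d\ge3$ and $s>1$. There are $N$ and $C$, depending only on $d,\sigma,M,s$, such that for every real $V$ satisfying (\ref{hyp}):\\
i) There are projections $\Pi(t)$ of rank at most $N$ with
$$\|\la x\ra^{-s}(1-\Pi(t))\psi(t)\|_{L^2_tL^2_x}\le C\|\psi_0\|_2 .$$
ii) For every antisymmetric $\Psi\in L^2((\R^d)^{N+1})$,
$$
\int_\R\big\|\la x_1\ra^{-s}\cdots\la x_{N+1}\ra^{-s}\,U(t,0)^{\otimes(N+1)}\Psi\big\|_2^2\dd t\le C\|\Psi\|_2^2.
$$
\end{corollary}

For slowly varying potentials we can identify the rank and the kernel of $\Pi$. Let $P_c(t)$ be the projection on the continuous spectrum of $-\Delta+V(t)$.

\begin{theorem}\label{slow}
Let $d,\sigma,M,q$ be as in Theorem \ref{main}. Let $\mc V$ be a set of real functions $W(x)$ with $|W|\le M\la x\ra^{-\sigma}$, and suppose that\\
i) $\mc V$ is compact in $L^\infty$;\\
ii) no $W\in\mc V$ has an eigenvalue or a resonance at zero, in the sense that $(-\Delta+W)\phi=0$ and $\la x\ra^{-5/4}\phi\in L^2$ imply $\phi=0$.\\
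Then there are $\eps,C>0$ such that, whenever
$$
V(t)\in\mc V\ \text{ for all }t,\qquad \sup_{|t-t'|\le1}\|V(t)-V(t')\|_\infty\le\eps,
$$
(\ref{str}) holds with $\ker\Pi(n)=\Ran P_c(n)$ for all $n\in\Z$. In particular the rank of $\Pi(t)$ is the number of negative eigenvalues.
\end{theorem}

Remarks:

1) Theorem \ref{main} says that
$$\psi(t)=\sum_{j\le N}c_j(t)\Phi_j(t)+\text{(dispersive part)},$$
where the profiles $\Phi_j$ depend on $V$ but not on the solution. We do not claim that $\Pi(t)$ is orthogonal or uniformly bounded on $L^2$. A source term in $L^1_tL^2_x$ can be added by Minkowski's inequality.

2) For $d\ge5$, (\ref{str}) is the exact endpoint estimate. For $d=3,4$ there is an arbitrarily small loss, and we do not know whether it can be removed. The proof confines it to a radial term of bounded frequency, which lies in $L^2_t\dot H^{1+\delta}_x$ for a small $\delta>0$. All the rest lies in $L^2_tL^{2^*}_x$.

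3) The condition $\sigma>2$ is optimal. For $M>(d-2)^2/4$ the operator $-\Delta-M\la x\ra^{-2}$ has infinitely many eigenvalues, and a Slater determinant of eigenfunctions violates Corollary \ref{cor} ii).

4) One cannot replace $\Pi(t)$ by finitely many conditions on $\psi_0$. Let $W\in C_c^\infty$ have a normalized eigenfunction $e$, and let $V=W$ on the intervals $[t_n,t_n+n]$, $n\ge1$, and $V=0$ elsewhere. Let $\psi_n$ be the solution with $\psi_n(t_n)=e$. Free waves tend weakly to zero, so the $t_n$ can be chosen inductively with $|\la\psi_m,\psi_n\ra|\le4^{-n}$ for $m<n$. Every solution satisfies
$$\int|\la e,\psi(t)\ra|^2\dd t\ge\sum_n n|\la\psi_n,\psi\ra|^2,$$
and the right side is unbounded on the unit ball of any subspace of finite codimension.

5) Theorem \ref{slow} applies when $\partial_tV$ is merely small in $L^\infty_{t,x}$, already in three dimensions. The projection $\Pi(n)$ has the same kernel as $1-P_c(n)$; only the eigenfunctions spanning its range are modified.

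\section{History of the problem}
Earlier global estimates on $\R^d$ fall into three groups: small potentials, recurrent potentials, and potentials whose variation dies out.

When $V$ is small in $L^\infty_tL^{d/2}_x$, the Strichartz estimates follow by iteration from those of Keel--Tao \cite[1998]{kt}. Rodnianski--Schlag \cite[2004]{rodsch} obtained the pointwise decay rate $t^{-3/2}$ for a class of small variable potentials on $\R^3$.

For periodic potentials, Galtbayar--Jensen--Yajima \cite[2004]{gjy} found the local decay rates. Goldberg \cite[2009]{gol} proved the endpoint Strichartz estimate under spectral assumptions on the Floquet operator. Soffer--Wu \cite[2022]{sw} treated finite sums of periodic potentials with $\sigma>6$. They obtained local decay and Strichartz estimates for scattering states when $d\ge8$, and for $d\ge5$ under a localization assumption on the bound states. Wu--Zhang--Zhou \cite[2026]{wzz} did this for the bi-Laplacian when $d\ge14$.

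Beceanu \cite[2011]{bec11} and Beceanu--Soffer \cite[2011]{bs} considered a fixed profile moved by the symmetries of the equation. Our starting point is Beceanu \cite[2014]{bec14}, where the profile may change. There the endpoint estimate for $P_c(t)\psi(t)$ on $\R^3$ is stated, with a sketch of proof, when $\partial_tV$ is in $L^p_t$ with $p<2$ and zero energy is always regular. The case $p=\infty$ is proposed for $d\ge5$. Our theorems do not contain that statement, which concerns $P_c(t)$ itself and allows singular potentials and source terms in $L^2_t$.

For general time dependence, the known results are qualitative decompositions into a free wave and a weakly localized part; see Tao \cite[2007]{tao} and the survey of Soffer \cite[2024]{sof}. That survey raises the problem of finding a substitute for $P_c$, and asks about local decay in dimensions three and four. Theorem \ref{main} and Remark 4 give an answer for arbitrary time dependence. The closest result in form is due to Metcalfe--Sterbenz--Tataru \cite[2017]{mst}. It gives local energy decay off finite-dimensional, time-dependent subspaces for almost stationary wave equations.

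Several of our tools are borrowed. Transferring estimates from the free equation by means of wave operators at each time is the strategy of \cite{bec14}. The translation representation is that of Lax--Phillips \cite{lp}. Incoming and outgoing cutoffs go back to Enss \cite{enss}, and they are applied to the two asymptotic states in \cite{tao,sw}.

\section{Proof}
\subsection{Idea of the proof}
Write $H_0=-\Delta$. Every solution has two asymptotic free waves $\psi_\pm(t)$. We show that at each time, outside finitely many directions, $\psi(t)$ is controlled by $\psi_\pm(t)$ in a weighted norm whose square is summable along the free flow.

Put $g=\psi(0)$ and $Z(t)=e^{itH_0}\psi(t)-g$. Conservation of mass reads
\begin{equation}\label{mass}
\|Z(t)\|_2^2=-2\re\la g,Z(t)\ra .
\end{equation}
We integrate this against $\la t\ra^{-1-\beta}$ with $\beta>1$. The left side then controls the source $V\psi$. The right side consists of radiation and compact terms, with one exception: for $d=3,4$ the charge $\int V\psi\dd x$ makes a scale-invariant contribution.

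For the weight $t^{-2}$ this contribution is a Hilbert transform in time. The components of the charge with negative energy, which do not radiate, then enter only through their value at $t=0$, and this is a term of rank one. (The same mechanism underlies the Julia--Carath\'eodory theorem on inner functions.) For $\beta=1+\delta$ they leave an error $O(\delta)$, which can be absorbed.

\subsection{The wave operators}
Fix $\rho$ with $2<\rho<\min(\sigma,5/2)$ and let $\beta=1+\delta$ with $0<\delta<\rho/2-1$. Thus
$$1<\beta<\rho/2<5/4.$$
Implicit constants may depend on $d,\sigma,M,\rho,\delta$. We reserve $C_0$ for constants that depend only on $d$ and $\rho$. Inner products are linear in the second variable, and
$$
\|f\|_{(m)}=\|f\|_{L^2_m}=\|\la x\ra^mf\|_2,\quad \ell_k=2^k,\quad \gamma=\tfrac{d-2}4,\quad w(t)=\la t\ra^{-1-\beta}.
$$

Take $0\le\varphi\in C_c^\infty(1/2,2)$ with $\sum_{k\in\Z}\varphi(\ell_k\omega)^2=1$ for $\omega>0$. Let $\varphi_k(\omega)=\varphi(\ell_k\omega)$ for $k\ge1$. Let $\varphi_0=\varphi$ on $(0,1]$ and $\varphi_0=1$ on $[1,\infty)$. For $k\ge0$ and $s\in\R$ define
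$$
T_kg(s)=\frac1{2\sqrt\pi}\int_0^\infty e^{-is\omega}\varphi_k(\omega)\,\omega^\gamma\,\hat g(\sqrt\omega\,\cdot)\dd\omega\ \in L^2(S^{d-1}).
$$
We denote the norm of $L^2(S^{d-1})$ by $|\cdot|$. By Plancherel's theorem,
$$
\la g,g'\ra=\sum_{k\ge0}\int\la T_kg(s),T_kg'(s)\ra\dd s,\qquad T_ke^{itH_0}g(s)=T_kg(s-t).
$$
So $T_kg(s)$ is the part of the free wave with energy about $1/\ell_k$ (or $\gtrsim1$ if $k=0$) that passes the origin at time $s$.

We identify $g$ with the sequence $(T_kg)$. For any sequence $F=(F_k(s))$ set
$$
\|F\|_X^2=\sum_k\int(\ell_k+|s|)^{-\beta}|F_k|^2\dd s,\qquad
\|F\|_{X'}^2=\sum_k\int(\ell_k+|s|)^{\beta}|F_k|^2\dd s.
$$
Then $|\la g,g'\ra|\le\|g\|_X\|g'\|_{X'}$ and, because $\beta>1$,
\begin{equation}\label{sum}
\sum_{n\in\Z}\|e^{-inH_0}g\|_X^2\les\|g\|_2^2.
\end{equation}

The \emph{charge} of $f\in L^2_\rho$ is $a(f)=\hat f(0)$ if $d\le4$; we put $a(f)=0$ if $d\ge5$. Let $\check1$ be the distribution whose Fourier transform is $1$, and $f^\flat=f-a(f)\check1$. For $k\ge1$,
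$$\zeta_k(s):=T_k\check1(s)=\ell_k^{-1-\gamma}\zeta(s/\ell_k),$$
where $\zeta$ is a Schwartz function of $s$, constant on the sphere. Put $\zeta_0=0$ and $T_k^\flat f=T_kf-a(f)\zeta_k$.

\begin{lemma}\label{loc}
For $\phi\in C_c^\infty(0,\infty)$ and $\ell\ge1$,
\begin{equation}\label{phys}
\begin{aligned}
\|\la x/\sqrt\ell\ra^{\rho/2}\phi(\ell H_0)f\|_2&\les\ell^{-\rho/4}\|f\|_{(\rho/2)},\\
\|\la x/\sqrt\ell\ra^{\rho}\phi(\ell H_0)f^\flat\|_2&\les\ell^{-\rho/2}\|f\|_{(\rho)}.
\end{aligned}
\end{equation}
Moreover $\int\la s/\ell_k\ra^{2m}|S_kf(s)|^2\dd s\les c_k\|f\|_{(m)}^2$ in each of the cases
$$
\begin{array}{llll}
\mathrm{(A)}&S_k=T_k,&m=\rho/2,&c_k=\ell_k^{-\rho/2};\\[2pt]
\mathrm{(B)}&S_k=T_k^\flat,&m=\rho,&c_k=\ell_k^{-\rho};\\[2pt]
\mathrm{(C)}&S_kf=a(f)\zeta_k,&m=\rho,&c_k=\ell_k^{-d/2}.
\end{array}
$$
\end{lemma}
\begin{proof}
By Sobolev's inequality, $F\mapsto\phi(|\xi|^2)F$ maps $\dot H^m$ to $H^m$ when $0<m<d/2$. By Morrey's inequality, $F\mapsto\phi(|\xi|^2)(F-F(0))$ does so when $d/2<m<d/2+1$. Rescaling gives (\ref{phys}).

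Since $\partial_\omega=(2|\xi|)^{-1}\partial_{|\xi|}$, we have $\|\la s\ra^mT_0f\|_2\les\|f\|_{(m)}$ for integers $m\ge0$, hence for all $m\ge0$ by interpolation. The same holds with $\varphi$ in place of $\varphi_0$. Rescaling this and using (\ref{phys}) gives (A) and (B) for $k\ge1$. Case (C) is immediate.
\end{proof}

To a source $f\in L^\infty_tL^2_\rho$ we associate
\begin{gather*}
Z(t)=-i\int_0^te^{it'H_0}f(t')\dd t',\qquad \overline Z=\int_\R w(t)Z(t)\dd t,\\
\mc N^2=\int_\R w(t)\|Z(t)\|_2^2\dd t.
\end{gather*}
Write $T_kf(t;s)$ for $(T_kf(t))(s)$, and similarly for $S_k$. By (B) and (C), the integrals
$$
Z_k(\pm\infty)(s)=-i\int_0^{\pm\infty}T_kf(t;s-t)\dd t
$$
converge absolutely in $L^2_{\rm loc}(ds)$. They define two sequences $Z(\pm\infty)$. The \emph{radiation} of $f$ is $r=(r_k)=Z(+\infty)-Z(-\infty)$.

If $\psi$ solves (\ref{eq}) with $\psi(0)=g$ and $f=V\psi$, then $e^{itH_0}\psi(t)=g+Z(t)$ is bounded in $L^2$. It therefore has weak limits
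$$
g_\pm=g+Z(\pm\infty),\qquad\|g_\pm\|_2\le\|g\|_2 .
$$
The maps $g\mapsto g_\pm$ are the adjoint wave operators. We put $\psi_\pm(t)=e^{-itH_0}g_\pm$.

\subsection{Estimates for the free equation}
We use two norms on sources:
$$
\|f\|_Y^2=\int w(t)\|f(t)\|_{(\rho)}^2\dd t,\qquad
\|f\|_{\tilde Y}^2=\int\la t\ra^{-\beta}\|f(t)\|_{(\rho/2)}^2\dd t.
$$
An inequality $F\le G+o(f)$ will mean the following. For every $\eps>0$ there are finitely many bounded linear functionals $\lambda_i$ on $Y$, depending only on $\eps,d,\rho,\delta$, such that
$$F\le G+\eps\|f\|_Y+\sum_i|\lambda_i(f)|.$$
If $K$ is a fixed compact operator from $Y$ to a Hilbert space, then $\|Kf\|=o(f)$.

\begin{lemma}\label{schur}
In any of the cases {\rm(A)--(C)}, given scalar kernels $b_k$ and a weight $v>0$, put
\begin{align*}
B_kf(s)&=\int b_k(s,t)\,S_kf(t;s-t)\dd t,\\
\Lambda_k(s)&=c_k\int|b_k(s,t)|^2\Big\la\frac{s-t}{\ell_k}\Big\ra^{-2m}\frac{dt}{v(t)}.
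\end{align*}
Then $\|B_kf\|_2^2\les\sup_s\Lambda_k(s)\int v(t)\|f(t)\|_{(m)}^2\dd t$.

Suppose in addition that $m=\rho$, that $v=w$, that each $b_k$ is bounded when $s$ is bounded, and that $\Lambda_k(s)\les\ell_k^{-c}\la s/\ell_k\ra^{-1}$ for some $c>0$. Then $(\sum_k\|B_kf\|_2^2)^{1/2}=o(f)$.
\end{lemma}
\begin{proof}
The first claim follows from the Cauchy--Schwarz inequality in $t$ and Lemma \ref{loc}.

For the second, we show that $(B_k)$ is compact. The first claim lets us discard, with small error in operator norm, large $k$, then large $|s|$, and then large $|t|$ (as $2\rho>2+\beta$). So let $k$ be fixed and $b_k$ be bounded with compact support.

If $k\ge1$, then $S_k:L^2_\rho\to L^2(ds)$ is compact by Rellich's theorem. Approximating it by operators of finite rank approximates $B_k$ by Hilbert--Schmidt operators.

If $k=0$, the same argument applies to the energies $\omega\les K$, cut off smoothly. The remaining part $S$ of $T_0$ satisfies $\|\la K^{1/2}s\ra Sf\|_2\les\|f\|_{(1)}$. By Cauchy--Schwarz it contributes an operator of norm $O(K^{-1/4})$.
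\end{proof}

Let $\chi(t)=\sgn(t)\int_{|t|}^\infty w$. By Fubini's theorem,
\begin{equation}\label{zbar}
T_k\overline Z(s)=-i\int_\R\chi(t)\,T_kf(t;s-t)\dd t.
\end{equation}

\begin{lemma}\label{easy}
One has
\begin{gather}
\int\la t\ra^{-\beta}\|e^{-itH_0}g\|_{(-\rho/2)}^2\dd t\les\|g\|_X^2,\label{free}\\
\|Z(\pm\infty)\|_X+\mc N+\|\overline Z\|_{X'}\les\|f\|_{\tilde Y}.\label{tilde}
\end{gather}
\end{lemma}
\begin{proof}
We use case (A) of Lemma \ref{schur}. Since $\rho>1+\beta>2$,
$$
\int\la t\ra^{\pm\beta}\Big\la\frac{s-t}{\ell_k}\Big\ra^{-\rho}\dd t\les\ell_k^\beta(\ell_k+|s|)^{\pm\beta},
$$
and $\sum_k\ell_k^{\beta-\rho/2}<\infty$. The upper sign gives the bound for $Z(\pm\infty)$. The lower sign gives
$$
\Big\|\int e^{itH_0}F(t)\dd t\Big\|_{X'}^2\les\int\la t\ra^\beta\|F(t)\|_{(\rho/2)}^2\dd t.
$$
This implies (\ref{free}) by duality, and the bound for $\overline Z$ on taking $F=\chi f$. Finally, $v=1$ gives $\|Z(t)\|_2^2\les|\int_0^t\|f\|_{(\rho/2)}^2|$, and integrating against $w$ bounds $\mc N$.
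\end{proof}

Sources in $Y$ are more delicate. Put $a(t)=a(f(t))$, $A(t)=\int_0^ta$, and
$$
\alpha_j=\ell_j^{-2-\gamma-\delta/2}\int\la t/\ell_j\ra^{-5}|A(t)|\dd t,\qquad\mc A^2=\sum_{j\ge0}\alpha_j^2 .
$$
These vanish if $d\ge5$. The essential point below is the factor $\delta$ in iii).

\begin{proposition}\label{lin}
For $f\in L^\infty_tL^2_\rho$,\\[2pt]
i) $\|1_{s<0}Z(+\infty)\|_X+\|1_{s>0}Z(-\infty)\|_X\le C_0\mc A+o(f)$;\\[2pt]
ii) $\mc A\le C_0\mc N+o(f)$, and $\mc A<\infty$;\\[2pt]
iii) $\|\overline Z\|_{X'}\le C_0\delta\mc A+C\|r\|_X+o(f)$.
\end{proposition}
\begin{proof}
The splitting $T_kf=T_k^\flat f+a\zeta_k$ divides each expression into a \emph{regular part} and a \emph{charge part}. The charge part is present only for $d=3,4$, where $\gamma\in\{1/4,1/2\}$.

If $|b_k(s,t)|\les\ell_k^{-\beta/2}b(s/\ell_k,t/\ell_k)$, then in case (B) with $v=w$ we have $\Lambda_k(s)\les\ell_k^{2-\rho}I(s/\ell_k)$, where
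$$
I(s)=\int b(s,t)^2\la s-t\ra^{-2\rho}\la t\ra^{1+\beta}\dd t.
$$
Such a regular part is thus $o(f)$ as soon as $I(s)\les\la s\ra^{-1}$.

\medskip
\emph{Proof of i).} The regular part has $b=\la s\ra^{-\beta/2}1_{st<0}$, so $I(s)\les\la s\ra^{2-2\rho}$. For the charge part and $s<0$, integration by parts gives
$$
\Big|\int_0^\infty a(t)\zeta_k(s-t)\dd t\Big|=\Big|\int_0^\infty A(t)\zeta_k'(s-t)\dd t\Big|\le C_0\ell_k^{\delta/2}\la s/\ell_k\ra^{-5}\alpha_k .
$$
This sequence has $X$ norm at most $C_0\mc A$. The case $s>0$ is symmetric.

\medskip
\emph{Proof of ii).} Let $d\le4$. By Cauchy--Schwarz and summation in $j$,
$$
\mc A^2\le C_0\int w(t)\la t\ra^{-d/2}|A(t)|^2\dd t.
$$
This is finite because $a$ is bounded.

Fix $t$, put $\ell=\la t\ra$, and let $\hat\phi(\xi)=(\ell/\pi)^{d/2}e^{-\ell|\xi|^2}$. Since $\hat f(t')$ is H\"older continuous of order $\rho-d/2$,
$$|a(t')-\la\phi,f(t')\ra|\le C_0\ell^{d/4-\rho/2}\|f(t')\|_{(\rho)}.$$
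Also $\la\phi,f(t')\ra=i\la e^{it'H_0}\phi,Z'(t')\ra$ and $\|\phi\|_2+\ell\|H_0\phi\|_2\le C_0\ell^{d/4}$. Integrating by parts over $[0,t]$, we get
$$
\frac{|A(t)|}{\la t\ra^{d/4}}\le C_0\Big(\|Z(t)\|_2+\frac1{\la t\ra}\Big|\int_0^t\|Z\|_2\Big|+\frac1{\la t\ra^{\rho/2}}\Big|\int_0^t\|f\|_{(\rho)}\Big|\Big).
$$
The map $z\mapsto\la t\ra^{-1}\int_0^tz$ has norm at most $C_0$ on $L^2(w\,dt)$, by Cauchy--Schwarz and Fubini. So the region $|t|>S$ contributes at most $C_0\mc N+C_0S^{1-\rho/2}\|f\|_Y$. On $|t|\le S$ the map $f\mapsto A$ is Hilbert--Schmidt. Taking $S$ large proves ii).

\medskip
\emph{Proof of iii). Step 1: decomposition of $\chi$.}
The odd homogeneous distribution $\chi^\circ=\beta^{-1}\sgn(t)|t|^{-\beta}$ can be written
$$\chi^\circ(t)=c_\beta\int e^{it\nu}\sgn(\nu)|\nu|^\delta\dd\nu,\qquad|c_\beta|\le C_0.$$
Take an even $\eta\in C_c^\infty(-1/8,1/8)$ equal to $1$ on $[-1/16,1/16]$, and put
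$$
\chi_k(t)=c_\beta\int e^{it\nu}\sgn(\nu)|\nu|^\delta\eta(\ell_k\nu)\dd\nu=\ell_k^{-\beta}\chi_0(t/\ell_k).
$$
The function $\chi_0$ is smooth, and $\chi_0-\chi^\circ$ decays rapidly at infinity together with its derivatives. Hence
$$
|\chi_0|\les\la t\ra^{-\beta},\qquad|\chi_0'|+|\chi-\chi_0|\les w,\qquad|\chi-\chi_k|\les\la t\ra^{-\beta}\la t/\ell_k\ra^{-1}.
$$
By (\ref{zbar}), $T_k\overline Z=\chi_kr_k-iD_k-iE_k$, where
\begin{align*}
D_k(s)&=\int(\chi_k(t)-\chi_k(s))\,T_kf(t;s-t)\dd t,\\
E_k(s)&=\int(\chi(t)-\chi_k(t))\,T_kf(t;s-t)\dd t.
\end{align*}
Clearly $\|(\chi_kr_k)\|_{X'}\les\|r\|_X$.

\emph{Step 2: the regular parts.}
For $D_k$ we have $b=\la s\ra^{\beta/2}|\chi_0(t)-\chi_0(s)|$. Where $|t-s|\le\la s\ra/2$ we use $|\chi_0(t)-\chi_0(s)|\les|t-s|\la s\ra^{-1-\beta}$; this region contributes $O(\la s\ra^{-1})$ to $I(s)$. Elsewhere we use the bound $\la t\ra^{-\beta}+\la s\ra^{-\beta}$ and $\la s-t\ra\gtrsim\la s\ra+\la t\ra$; this contributes $O(\la s\ra^{2-2\rho})$.

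For $E_k$, a change of variables gives
$$
\Lambda_k(\ell_ks)\les\ell_k^{2-\rho}\la s\ra^\beta\int|t|^{1-\beta}\la t\ra^{-2}\la s-t\ra^{-2\rho}\dd t\les\ell_k^{2-\rho}\la s\ra^{-1}.
$$
So both regular parts are $o(f)$ in $X'$. The same argument covers the charge parts for $k=1,2$. From now on $d\le4$, and we treat the charge parts for $k\ge3$.

\emph{Step 3: the charge at positive energies is controlled by the radiation.}
For $i\ge1$ let $a_i$ be obtained from $a$ by multiplying its component $e^{-it\tau}$ by $\varphi_i(\tau)^2$. Put
$$
p_i^2=\ell_i^{-\beta-2\gamma}\int\la t/\ell_i\ra^{-2-\beta}|a_i(t)|^2\dd t.
$$
We have $a_i=\ell_i^{\gamma-1}\kappa(\cdot/\ell_i)*\zeta_i*a$ for a fixed Schwartz function $\kappa$. Therefore
$$p_i^2\les\ell_i^{-\beta}\int\la s/\ell_i\ra^{-2-\beta}|\zeta_i*a|^2\dd s.$$
Now $\zeta_i*a(s)$ differs from $\int T_if(t;s-t)\dd t$, which has modulus $|r_i(s)|$, by a regular part. This regular part has $b=\la s\ra^{-1-\beta/2}$, so $I(s)\les\la s\ra^{-1}$. We conclude that
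\begin{equation}\label{pos}
\Big(\sum_{i\ge1}p_i^2\Big)^{1/2}\le C\|r\|_X+o(f).
\end{equation}

We shall use the following fact. If $\phi(t)=\int e^{it\tau}\hat\phi(\tau)\dd\tau$ is a Schwartz function whose frequencies $\tau$ lie in $(0,1/2]\cap[1/(32\ell_j),3/\ell_j]$, then
\begin{equation}\label{repl}
\int\phi\,a\dd t=\sum_{i\ge1,\ |i-j|\le6}\int\phi\,a_i\dd t.
\end{equation}

\emph{Step 4: the charge part of $D_k$.}
The function $t\mapsto(\chi_k(t)-\chi_k(s))\zeta_k(s-t)$ has frequencies in $[3/(8\ell_k),17/(8\ell_k)]$, so (\ref{repl}) applies with $j=k$. Since $|\chi_0(t)-\chi_0(s)|\les\la s\ra^{-1-\beta}\la s-t\ra^{2+\beta}$, the charge part of $D_k(s)$ is bounded by a constant times
$$
\ell_k^{-\beta-\gamma}\la s/\ell_k\ra^{-1-\beta}\sum_{|i-k|\le6}\ \int\Big\la\frac{s-t}{\ell_k}\Big\ra^{-5}|a_i(t)|\frac{dt}{\ell_k}.
$$
The $X'$ norm of this sequence is $\les(\sum p_i^2)^{1/2}$.

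\emph{Step 5: the charge part of $E_k$.}
We split $\chi-\chi_k$ into pieces. A piece bounded by $Cw(t)$, uniformly in $k$, contributes $o(f)$. Indeed, case (C) of Lemma \ref{schur} then applies, with
$$
\Lambda_k(s)\les\ell_k^{\beta-d/2}\la s/\ell_k\ra^\beta\int w(t)\Big\la\frac{s-t}{\ell_k}\Big\ra^{-2\rho}\dd t\les\ell_k^{\beta-d/2}\la s/\ell_k\ra^{-1}.
$$
This disposes of $\chi-\chi_0$.

Put $\theta(\nu)=\eta(\nu)-\eta(2\nu)$, which is supported in $1/32\le|\nu|\le1/8$. Using $\sgn\nu=2\cdot1_{\nu>0}-1$, we write the symbol of $c_\beta^{-1}(\chi_0-\chi_k)$ as
\begin{multline}\label{symb}
\sum_{0\le j<k}\sgn(\nu)\big(|\nu|^\delta-\ell_k^{-\delta}\big)\theta(\ell_j\nu)\\
+\ell_k^{-\delta}\Big(2\sum_{0\le j<k}1_{\nu>0}\,\theta(\ell_j\nu)+\eta(\ell_k\nu)\Big)-\ell_k^{-\delta}\eta(\nu).
\end{multline}
The last term gives a function bounded by $Cw$, so it contributes $o(f)$.

The other terms give expressions of the form
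$$
\Phi(s)=\int\ell_j^{-1}\kappa(t/\ell_j)\,\zeta_k(s-t)\,a(t)\dd t,\qquad0\le j\le k,
$$
with $\kappa$ a Schwartz function. The $t$ derivative of the kernel is at most
$$C_\kappa\,\ell_j^{-2}\ell_k^{-1-\gamma}\la t/\ell_j\ra^{-5}\la s/\ell_k\ra^{-5},$$
where $C_\kappa$ depends only on $d$ and finitely many seminorms of $\kappa$. Integrating by parts,
\begin{equation}\label{Phi}
\|(\ell_k+|s|)^{\beta/2}\Phi\|_2\le C_\kappa\,\ell_k^{\delta/2-\gamma}\ell_j^{\delta/2+\gamma}\alpha_j .
\end{equation}
If $a$ is replaced by $a_i$ with $|i-j|\le6$, then Cauchy--Schwarz, without integration by parts, gives (\ref{Phi}) with $p_i$ in place of $\alpha_j$.

In the middle group of (\ref{symb}), the frequencies of $\kappa(t/\ell_j)\zeta_k(s-t)$ are positive and satisfy the hypothesis of (\ref{repl}), because $k\ge3$. This group therefore contributes at most
$$C\sum_{j\le k}(\ell_j/\ell_k)^{\gamma+\delta/2}\sum_{|i-j|\le6}p_i,$$
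whose $\ell^2_k$ norm is controlled by (\ref{pos}).

In the first sum of (\ref{symb}) we have
$$|\nu|^\delta-\ell_k^{-\delta}=\ell_j^{-\delta}\big(|\ell_j\nu|^\delta-2^{-(k-j)\delta}\big).$$
On the support of $\theta$, the function $u\mapsto|u|^\delta-2^{-(k-j)\delta}$ and each of its derivatives are $O(\delta(k-j))$, with constants independent of $\delta$. By (\ref{Phi}) this sum contributes at most
$$
C_0\,\delta\sum_{j<k}(k-j)(\ell_j/\ell_k)^{\gamma-\delta/2}\alpha_j .
$$
Since $\gamma-\delta/2\ge1/8$, the $\ell^2_k$ norm of this is at most $C_0\delta\mc A$. This proves iii).
\end{proof}

\subsection{A lower bound for the wave operators}
We return to a solution $\psi$ of (\ref{eq}) with $\psi(0)=g$, and let $Z,\overline Z,\mc N$ be associated with $f=V\psi$. For $R\ge1$ split $f=f^1+f^2$, where
$$
f^1=Ve^{-itH_0}Z(t)+1_{|x|\le R}Ve^{-itH_0}g,\qquad f^2=1_{|x|>R}Ve^{-itH_0}g.
$$
Both terms lie in $L^\infty_tL^2_\rho$ and depend linearly and continuously on $g\in L^2$. Let $A,\alpha_j,\mc A$ be associated with $f^1$, and put
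$$
\mc M(g)=\|g\|_X+\mc N+\mc A+\|f^1\|_Y+\|f^2\|_{\tilde Y}<\infty .
$$

\begin{proposition}\label{key}
If $\delta$ is small enough in terms of $d$ and $\rho$, there are $R$, $C$ and bounded linear functionals $\lambda_1,\dots,\lambda_N$ on $Y$, depending only on $d,\sigma,M,\rho,\delta$, such that for all real $V$ satisfying (\ref{hyp}) and all $g\in L^2$,
$$
\mc M(g)\le C\big(\|g_+\|_X+\|g_-\|_X\big)+\sum_{i=1}^N|\lambda_i(f^1)|.
$$
\end{proposition}
\begin{proof}
Apply Proposition \ref{lin} to $f^1$ and (\ref{tilde}) to $f^2$. Use $g=g_+-Z(+\infty)$ for $s<0$ and $g=g_--Z(-\infty)$ for $s>0$. Note also that the radiations of $f^1$ and $f^2$ add up to $g_+-g_-$. We obtain
$$
\|g\|_X\le C_0\mc A+\mc E,\qquad\mc A\le C_0\mc N+\mc E,\qquad\|\overline Z\|_{X'}\le C_0\delta\mc A+\mc E,
$$
where
$$\mc E=C\big(\|g_+\|_X+\|g_-\|_X+\|f^2\|_{\tilde Y}\big)+o(f^1)$$
and $C$ does not depend on $R$.

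Integrating (\ref{mass}) against $w$ gives $\mc N^2\le2\|g\|_X\|\overline Z\|_{X'}$. Hence
$$
\mc N^2\le2\big(C_0^2\mc N+(C_0+1)\mc E\big)\big(C_0^2\delta\mc N+(C_0+1)\mc E\big).
$$
If $4C_0^4\delta\le1$, it follows that $\mc N\les\mc E$, and then that $\|g\|_X+\mc N+\mc A\les\mc E$.

By (\ref{hyp}) and (\ref{free}),
$$
\|f^2\|_{\tilde Y}\les R^{\rho-\sigma}\|g\|_X,\qquad\|f^1\|_Y\les\mc N+R^{\rho/2}\|g\|_X .
$$
Fix $R$ so large that the term $\|f^2\|_{\tilde Y}$ in $\mc E$ is absorbed. Then fix $\eps$ in the definition of $o(f^1)$ so small that $\eps\|f^1\|_Y$ is absorbed.
\end{proof}

\subsection{The Strichartz estimate}\label{sec:str}
Fix $\delta$ as in Proposition \ref{key}; if $d\le4$, require also $2d/(d-2\beta)\le q$.

We use the endpoint estimates of Keel--Tao \cite{kt}:
$$
\|e^{-itH_0}g\|_{L^2_tL^{2^*}_x}\les\|g\|_2,\qquad
\Big\|\int_{t'\lessgtr t}e^{i(t'-t)H_0}F(t')\dd t'\Big\|_{L^2_tL^{2^*}_x}\les\|F\|_{L^2_tL^{(2^*)'}_x}.
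$$
Take $\tilde\varphi\in C_c^\infty(0,\infty)$ equal to $1$ on the support of $\varphi$, and put $Q_j=\tilde\varphi(\ell_jH_0)$ for $j\in\Z$. By Littlewood--Paley theory, $\sum_j\|Q_jF\|_p^2\les\|F\|_p^2$ for $1<p\le2$. Also $\|\sum u_j\|_{2^*}^2\les\sum\|u_j\|_{2^*}^2$ if each $u_j$ has frequencies $|\xi|^2\sim1/\ell_j$.

Choose a smooth $\vartheta$ with $\vartheta(u)+\vartheta(-u)=1$ and $\vartheta(u)=0$ for $u\le-1/2$. Define the outgoing and incoming cutoffs
$$
P_\pm=Q_0\,p_\pm(x,D),\qquad p_\pm(x,\xi)=\varphi(|\xi|^2)^2\,\vartheta\Big(\pm\frac{x\cdot\xi}{\la x\ra|\xi|}\Big).
$$
Let $P^j_\pm$ be their conjugates by dilation, so that $P_+^j+P_-^j=\varphi(\ell_jH_0)^2$ and $P_\pm^j=P_\pm^jQ_j$. The kernel of $P_\pm$ decays rapidly off the diagonal, so the $P^j_\pm$ are uniformly bounded on every $L^p$.

For $s\ge0$ and $m\ge0$ one has
\begin{equation}\label{enss}
\|P^j_\pm e^{\pm isH_0}F\|_2\les_m\la s/\ell_j\ra^{-m}\|\la x/\sqrt{\ell_j}\ra^mF\|_2 .
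\end{equation}
To see this, we may take $j=0$ and $s$ large. On the support of $p_\pm$ we have $|x\pm2s\xi|\ge c(|x|+s)$. By nonstationary phase, the kernel of $p_\pm(x,D)e^{\pm isH_0}$ is $O((|x|+s)^{-\infty})$ for $|y|\le cs/2$. For $|y|>cs/2$ we use $L^2$ boundedness and the weight.

By Duhamel's formula and the definition of $g_\pm$,
\begin{equation}\label{dec}
\begin{gathered}
\varphi(\ell_jH_0)^2\psi(t)=P^j_+\psi_+(t)+P^j_-\psi_-(t)+u_j(t),\\
u_j(t)=i\sum_\pm\int_t^{\pm\infty}P^j_\pm e^{i(t'-t)H_0}f(t')\dd t'.
\end{gathered}
\end{equation}
For $n\in\Z$ define a norm on solutions by
$$
h_n(\psi)^2=2^{-|n|}\|\psi_0\|_2^2+\sum_\pm\Big(\|\psi_\pm(n)\|_X^2+\sum_{j\in\Z}\|Q_j\psi_\pm\|^2_{L^2([n,n+1];L^{2^*})}\Big).
$$
By (\ref{sum}) and the free Strichartz estimate,
\begin{equation}\label{hn}
\sum_{n\in\Z}h_n(\psi)^2\les\|\psi_0\|_2^2 .
\end{equation}

\begin{lemma}\label{unit}
$\|\psi\|_{L^2([0,1];L^{2^*}+L^q)}\les h_0(\psi)+\mc M(g)$.
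\end{lemma}
\begin{proof}
Sum (\ref{dec}) over $j\in\Z$. The terms with $\psi_\pm$ are bounded by $h_0(\psi)$. It remains to estimate $\sum u_j(t)$ for $t\in[0,1]$. We use Bernstein's inequality $\|P^j_\pm F\|_{2^*}\les\ell_j^{-1/2}\|P_\pm^jF\|_2$.

\emph{High frequencies, $j\le0$.} For $t'\in[-1,2]$ we use the inhomogeneous Strichartz estimate and the two Littlewood--Paley inequalities. Since $\la x\ra^{-\rho/2}\in L^d$, they give the bound
$$\|f\|_{L^2([-1,2];L^{(2^*)'})}\les\|f\|_{L^2([-1,2];L^2_{\rho/2})}\les\mc M(g).$$
For the other $t'$, (\ref{enss}) bounds the integrand in $L^{2^*}$ by $\ell_j^{(m-1)/2}\la t'\ra^{-m}\|f(t')\|_{(m)}$. Take $m=\rho$ for $f^1$ and $m=\rho/2$ for $f^2$. The integral in $t'$ is $\les\mc M(g)$ by Cauchy--Schwarz, and the sum in $j$ converges.

\emph{Low frequencies, $j\ge1$.} Write $f=f^2+(f^1)^\flat+a\check1$, where $a=a(f^1)$. By (\ref{phys}) and (\ref{enss}), the first two terms contribute to $\|u_j(t)\|_{2^*}$ at most a constant times
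\begin{align*}
\ell_j^{-1/2-\rho/4}\int\la t'/\ell_j\ra^{-\rho/2}\|f^2\|_{(\rho/2)}\dd t'&\les\ell_j^{\beta/2-\rho/4}\|f^2\|_{\tilde Y},\\
\ell_j^{-1/2-\rho/2}\int\la t'/\ell_j\ra^{-\rho}\|f^1\|_{(\rho)}\dd t'&\les\ell_j^{(1+\beta-\rho)/2}\|f^1\|_Y .
\end{align*}
Both exponents are negative. This finishes the proof for $d\ge5$.

For $d\le4$ there remains the contribution $u_j^a$ of $a\check1$, which is radial. By (\ref{enss}),
$$\|\partial_s^iP^j_\pm e^{\pm isH_0}\check1\|_2\les\ell_j^{-d/4-i}\la s/\ell_j\ra^{-5},\qquad i=0,1,\quad s\ge0.$$
Integration by parts in $t'$ gives
$$\|u_j^a(t)\|_2\les\ell_j^{-d/4}|A(t)|+\ell_j^{\beta/2}\alpha_j,$$
and $|A(t)|\les\|f^1\|_Y$ on $[0,1]$. Hence $\|\sum_{j\ge1}u_j^a(t)\|_{\dot H^\beta}\les\mc M(g)$. This sum has bounded frequency, so the same bound holds in $L^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{key} and Lemma \ref{unit} with initial time $n$. The asymptotic states are then $\psi_\pm(n)$. We obtain a closed subspace $\mc L_n\subset L^2$ of codimension at most $N$ such that
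\begin{equation}\label{Ln}
\psi(n)\in\mc L_n\quad\Longrightarrow\quad\|\psi\|_{L^2([n,n+1];L^{2^*}+L^q)}\les h_n(\psi).
\end{equation}

Regard $h_n$ as a norm on the data $\psi(n)$; it is equivalent to the $L^2$ norm. By Auerbach's lemma, the quotient $L^2/\mc L_n$, normed by $h_n$, has a basis of unit vectors whose dual functionals $e_i^*$ have norm one. Lift this basis to vectors $e_i\in L^2$ with $h_n(e_i)\le2$, and put
$$\Pi(n)=\sum_ie_i^*(\cdot)\,e_i .$$
This is a projection with kernel $\mc L_n$, and $1-\Pi(n)$ has norm at most $1+2N$ with respect to $h_n$.

Let $\Pi(t)=U(t,n)\Pi(n)U(n,t)$ on $[n,n+1)$. On this interval, $(1-\Pi(t))\psi(t)$ coincides with the solution whose value at time $n$ is $(1-\Pi(n))\psi(n)\in\mc L_n$. By (\ref{Ln}) its norm there is $\les(1+2N)h_n(\psi)$. Square, sum over $n$, and use (\ref{hn}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part i) follows from H\"older's inequality, with $q$ chosen so that $d/2-d/q<s$.

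For ii), let $B(t)=\la x\ra^{-s}U(t,0)$, a contraction. Let $G(t)$ be the orthogonal projection onto $\la x\ra^{-s}\Ran\Pi(t)$. By i),
$$\int\|(1-G(t))B(t)g\|_2^2\dd t\les\|g\|_2^2.$$
Since $G(t)$ has rank at most $N$, the operator $G(t)^{\otimes(N+1)}$ annihilates the antisymmetric function $B(t)^{\otimes(N+1)}\Psi$. Hence
$$
\|B(t)^{\otimes(N+1)}\Psi\|_2^2\le\sum_{j=1}^{N+1}\big\|\big((1-G(t))B(t)\big)_j\Psi\big\|_2^2,
$$
where the subscript means that the operator acts in the variable $x_j$. Now integrate in $t$.
\end{proof}

\subsection{Slowly varying potentials}
We use two classical facts about $H=H_0+W$, where $W$ is real and $|W|\les\la x\ra^{-\sigma}$. First, $H$ has no positive eigenvalues \cite{kato}. Second, if $g$ is orthogonal to all eigenfunctions, then $e^{itH_0}e^{-itH}g$ converges in $L^2$ as $t\to+\infty$ (asymptotic completeness \cite{agmon}).

\begin{proof}[Proof of Theorem \ref{slow}]
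The codimension of $\Ran P_c(n)$ is at most the number of negative eigenvalues of $H_0-M\la x\ra^{-\sigma}$, which is finite. By Section \ref{sec:str} and translation in time, it suffices to show that for small $\eps$, uniformly in $V$,
$$
\mc M(g)\les\|g_+\|_X+\|g_-\|_X\qquad\text{for all }g\in\Ran P_c(0).
$$
We can then take $\mc L_n=\Ran P_c(n)$ in (\ref{Ln}).

Suppose this fails. Then there are potentials $V_n$, with $\eps_n\to0$, and solutions $\psi_n$ such that $\mc M(g_n)=1$ and $\|g_{n,\pm}\|_X\to0$. Here $g_n=\psi_n(0)$ is orthogonal to the eigenfunctions of $H_n=H_0+V_n(0)$.

Pass to a subsequence. We may assume that $V_n(t)\to W\in\mc V$ in $\la x\ra^{-\rho}L^\infty$, locally uniformly in $t$. We may also assume that
$$
f_n^1\rightharpoonup f^1\text{ in }Y,\qquad f_n^2\rightharpoonup f^2\text{ in }\tilde Y,\qquad\psi_n\rightharpoonup\psi\text{ in }L^2(w\,dt;L^2_{-\rho/2}),
$$
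the last by (\ref{free}). Then $i\partial_t\psi=H\psi$ with $H=H_0+W$, and $f:=f^1+f^2=W\psi$.

Proposition \ref{key} shows that $f^1\ne0$. It follows that $\psi\ne0$. Indeed, if $\psi=0$, then $Z_n\rightharpoonup0$ locally in time. So $e^{-itH_0}g_n=\psi_n-e^{-itH_0}Z_n\rightharpoonup0$, which gives $f^2=0$ and then $f^1=0$. We now reach a contradiction by proving that $\psi=0$.

\emph{Step 1: $\psi(t)$ is orthogonal to the eigenfunctions of $H$.}
Let $He=Ee$; necessarily $E<0$. Let $e_n$ be the spectral projection of $e$ for $H_n$ onto a small interval around $E$. Eigenfunctions of $H_n$ with eigenvalue near $E$ decay exponentially, uniformly in $n$. Hence $e^{-itH_n}e_n\to e^{-itE}e$ in $L^2_{\rho/2}$, locally uniformly in $t$.

The function $\la e^{-itH_n}e_n,\psi_n(t)\ra$ vanishes at $t=0$. Its derivative is
$$-i\la e^{-itH_n}e_n,(V_n(t)-V_n(0))\psi_n(t)\ra,$$
which tends to zero in $L^1_{\rm loc}$. So $\la e,\psi(t)\ra=0$.

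\emph{Step 2: time averages of $\psi$ lie in $L^2$.}
By (\ref{free}), the terms $P^j_\pm\psi_{n,\pm}$ in (\ref{dec}) tend to zero. By (\ref{enss}), the map $f\mapsto u_j(t)$ is bounded from $Y$ and from $\tilde Y$ to $L^2$, with norm $O_j(\la t\ra^3)$. In the limit,
$$\|\varphi(\ell_jH_0)^2\psi(t)\|_2\les_j\la t\ra^3 .$$
Let $\hat\kappa\in C_c^\infty(\R\setminus\{0\})$ and let $\psi^\kappa=\kappa*\psi$, the convolution being in time. On the time frequencies of $\psi^\kappa$, the operator $i\partial_t-H_0$ is elliptic outside finitely many dyadic shells in $\xi$. Since $f\in L^2(w\,dt;L^2)$, the part of $\psi^\kappa(t)$ outside these shells is also in $L^2$. Therefore $\psi^\kappa\in L^\infty_{\rm loc}(\R;L^2)$ and $\psi^\kappa(t)=e^{-itH}\psi^\kappa(0)$.

\emph{Step 3: these averages do not radiate.}
Let $\hat\phi\in C_c^\infty(\R^d\setminus\{0\})$. Then $\|\phi\|_{X'}<\infty$, and $\|e^{-itH_0}\phi\|_{(-m)}\les\la t\ra^{-m}$ by nonstationary phase. Since $\|g_{n,+}\|_X\to0$, Duhamel's formula gives in the limit
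$$
\la e^{-itH_0}\phi,\psi(t-\tau)\ra=i\int_{t-\tau}^\infty\la e^{-i(t'+\tau)H_0}\phi,f(t')\ra\dd t'.
$$
Take $m=\rho$ for $f^1$ and $m=\rho/2$ for $f^2$. The right side is $O(\la\tau\ra^3)$ uniformly in $t$, and it tends to zero as $t\to+\infty$. Integrating against $\kappa(\tau)$, we find that $e^{itH_0}e^{-itH}\psi^\kappa(0)\rightharpoonup0$. By Step 1 and asymptotic completeness, $\psi^\kappa=0$.

Thus the Fourier transform of $\psi$ in time is supported at the origin, and $\psi$ is a polynomial in $t$. It is square integrable against $w$, so it is constant in $t$. Then $H\psi=0$ with $\psi\in L^2_{-5/4}$, and hypothesis ii) gives $\psi=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975), 151--218.
\bibitem{bec11} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011), 417--477.
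\bibitem{bec14} M. Beceanu, \emph{Potentiels variables et \'equations dispersives}, S\'eminaire Laurent Schwartz 2013; arXiv, October 2014.
\bibitem{bs} M. Beceanu, A. Soffer, \emph{The Schr\"odinger equation with a potential in rough motion}, arXiv:1103.0521.
\bibitem{enss} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering I}, Comm. Math. Phys. 61 (1978), 285--291.
\bibitem{gjy} A. Galtbayar, A. Jensen, K. Yajima, \emph{Local time-decay of solutions to Schr\"odinger equations with time-periodic potentials}, J. Stat. Phys. 116 (2004), 231--282.
\bibitem{gol} M. Goldberg, \emph{Strichartz estimates for the Schr\"odinger equation with time-periodic $L^{n/2}$ potentials}, J. Funct. Anal. 256 (2009), 718--746.
\bibitem{kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.
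\bibitem{kt} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
\bibitem{lp} P. Lax, R. Phillips, \emph{Scattering Theory}, Academic Press, 1967.
\bibitem{mst} J. Metcalfe, J. Sterbenz, D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, arXiv:1703.08064.
\bibitem{rodsch} I. Rodnianski, W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004), 451--513.
\bibitem{sof} A. Soffer, \emph{A new paradigm for scattering theory of linear and nonlinear waves: review and open problems}, arXiv:2408.14269.
\bibitem{sw} A. Soffer, X. Wu, \emph{Local decay estimates}, arXiv:2211.00500.
\bibitem{tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.
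\bibitem{wzz} J. Wu, T. Zhang, R. Zhou, \emph{Local decay estimates for the bi-Laplacian nonautonomous Schr\"odinger equation}, arXiv:2603.25553.
\end{thebibliography}

\end{document}
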